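\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\renewcommand{\S}{\mathbb S}
\renewcommand{\O}{\Omega}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\cX}{\mathcal X}
\newcommand{\cV}{\mathcal V}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\jv}{\langle v\rangle}

\begin{document}

\title[The Boltzmann equation past an obstacle]{Optimal Regularity of the Boltzmann Equation Past an Obstacle, and Singularities Created by Collisions}
\author{Claude}
\date{Autonomous unpublished manuscript}

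\begin{abstract}
We determine the regularity of the hard-sphere Boltzmann equation away from the grazing trajectories, outside any smooth uniformly convex obstacle with specular reflection. A bounded solution with smooth compatible data is $C^{4-}$ off the grazing set for as long as it exists, and its velocity moments are $C^{4-}$ everywhere inside the gas. The exponent $4$ for the solution is optimal. Collisions between two grazing particles create a second singular hypersurface, made of trajectories that never touch the obstacle. For a ball of radius $R$, these pass at distance $\sqrt2R$ from the centre.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The density $F(t,x,v)$ of a dilute gas of hard spheres obeys
\begin{equation}\label{B}
\p_tF+v\cdot\nabla_xF=Q(F,F),\qquad F|_{t=0}=F_0 .
\end{equation}
Here $Q(f,g)=Q^+(f,g)-\nu(g)f$, with
\[
Q^+(f,g)=\int_{\R^3}\!\int_{\S^2}|(v-v_*)\cdot\eta|\,f(v')g(v'')\,d\eta\,dv_*,\qquad
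\nu(g)=2\pi\int_{\R^3}|v-v_*|\,g(v_*)\,dv_*,
\]
and $v'=v-((v-v_*)\cdot\eta)\eta$, $v''=v+v_*-v'$.

A wall makes the solutions of \eqref{B} singular even when the data are smooth. In convex domains, Guo, Kim, Tonon and Trescases \cite{GKTT1} obtained first derivatives away from the grazing boundary, and Chen and Kim \cite{CK} obtained $C^{1,\beta}$ for a stationary problem. Around a convex body, trajectories tangent to the wall carry the singularity into the gas. Under diffuse reflection it is a discontinuity, as Sone and Takata \cite{ST} observed and Kim \cite{K} proved, and the solution has bounded variation \cite{GKTT2}. Under specular reflection, Kim and Lee \cite{KL} proved $C^{0,\frac12-}$ regularity for a short time. An and Lee \cite{AL} reached the exponent $\frac12$, which is that of the billiard flow at a grazing trajectory.

The results on obstacles measure the solution at its worst points. They leave open how regular it is elsewhere, and whether the grazing trajectories are the only ones that carry a singularity. The billiard flow is smooth on all other trajectories, and the known propagation theorems \cite{BD,DLY} describe singularities that simply follow the characteristics. So one would expect a smooth solution off the grazing set. Yet we know of no result in a non-convex domain that gives even two derivatives there. We show that the expectation is correct up to four derivatives and wrong beyond.

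\begin{theorem}[Informal statement]
Outside a smooth uniformly convex obstacle with specular reflection, every bounded solution with smooth compatible data is $C^{4-}$ away from the grazing trajectories. For generic data near equilibrium, it is no better than $C^4$ along the lines that lie in two perpendicular tangent planes of the obstacle.
\end{theorem}

The difficulty is that a collision mixes all the velocities at a point, and at every point of the gas some of them have grazed the obstacle. Their first derivatives are integrable, which is what \cite{KL,AL} use. Their second derivatives are not. The standard remedy is to differentiate only along vector fields tangent to the singular set, as Melrose and Ritter \cite{MR} do for nonlinear waves. But this conormal regularity is destroyed by $Q^+$, precisely because $Q^+$ creates new singularities. Such a creation is known for semilinear hyperbolic systems, by work of Rauch and Reed \cite{RR}. It appears to be new for the Boltzmann equation.

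\begin{definition}\label{dom}
The obstacle is $\mathcal O=\{\xi<0\}\ne\emptyset$ and the gas occupies $\O=\{\xi>0\}$. Here $\xi\in C^\infty(\R^3)$ satisfies $\nabla^2\xi\ge\theta_\O I$ with $\theta_\O>0$, and its derivatives of order at least two are bounded. We put $n=\nabla\xi/|\nabla\xi|$.
\end{definition}

Every smooth convex body of positive curvature has such a defining function: square its gauge, subtract one, and smooth near the origin. The boundary condition is
\begin{equation}\label{spec}
F(t,x,v)=F(t,x,R_xv)\quad\text{for }x\in\p\O,\qquad R_xv=v-2(v\cdot n(x))n(x).
\end{equation}
We write $\mu=e^{-|v|^2/2}$, $\hat v=v/|v|$ and $r=r(v)=\min\{1,|v|\}$.

\section{Main Theorems and Scheme of Proof}

Let $(X(s),V(s))$ be the billiard trajectory that passes through $(x,v)$ at time $t$. It bounces at most once. A \emph{bounded solution} on $[0,T]$ is a function with $|F|\le Ce^{-\vartheta_0|v|^2}$, for some $\vartheta_0>0$, and
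\[
F(t,x,v)=F_0(X(0),V(0))+\int_0^tQ(F,F)(s,X(s),V(s))\,ds .
\]

\begin{definition}[Grazing set]
For $\omega\in\S^2$, let $y=x-\ell\omega$ be the point at which $\xi$ is least on the line $x+\R\omega$. Put
\[
\phi(x,\omega)=\xi(y),\qquad u(x,\omega)=\operatorname{sgn}(\ell)\sqrt{\xi(x)-\phi}.
\]
We regard these as functions of $(x,v)$ through $\omega=\hat v$. The tangent lines form the set $\Sigma=\{\phi=0\}$. The \emph{grazing set} is its downstream half $\Sigma^+=\{\phi=0,\ u\ge0\}$.
\end{definition}

\begin{definition}[Orthoptic set]
Let $\Sigma^\perp$ be the set of $(x,v)$, $v\neq0$, such that the line $x+\R v$ lies in two perpendicular planes tangent to $\mathcal O$, at points $y_1,y_2$ with $(x-y_i)\cdot v>0$. For such $(x,v)$ put $\sigma(x,v)=\max_i(x-y_i)\cdot v/|v|^2$.
\end{definition}

There is a three-parameter family of such lines, and none of them meets $\overline{\mathcal O}$. For the ball $|x|<R$,
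\[
\Sigma^+=\{|x\times\hat v|=R,\ x\cdot v\ge0\},\qquad
\Sigma^\perp=\{|x\times\hat v|=\sqrt2R,\ x\cdot v>0\}.
\]

\begin{definition}[Compatible data]
A datum $F_0\in C^\infty(\overline\O\times\R^3)$ is \emph{compatible} if each of its derivatives is $O(e^{-\vartheta_0|v|^2})$, and if \eqref{spec} holds for all the formal time derivatives $F_k$, $k\geq0$, defined by
\[
F_{k+1}=-v\cdot\nabla_xF_k+\sum_{j=0}^k\binom kjQ(F_j,F_{k-j}).
\]
\end{definition}

Let $\mathcal H$ be the Fr\'echet space of real smooth functions $h$ on $\overline\O\times\R^3$ such that $h$ and all its derivatives are bounded, and $h$ agrees with a constant to infinite order on $\p\O\times\R^3$. For $h\in\mathcal H$ the datum $\mu h$ is compatible.

\begin{theorem}[Main theorem]\label{main}
Let $F$ be a bounded solution on $[0,T]$ with a compatible datum. Then $F$ is continuous, and for every $s<4$:
\begin{enumerate}
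\item[(i)] $F$ is locally $C^s$ on $[0,T]\times\big(\{(x,v)\in\O\times\R^3:v\ne0\}\setminus\Sigma^+\big)$;
\item[(ii)] for every polynomial $p$, the moment $\int p(v)F\,dv$ is locally $C^s$ on $[0,T]\times\O$.
\end{enumerate}
The estimates depend on $F$ only through the constants in the hypotheses, and $F$ may be complex-valued.
\end{theorem}

\begin{theorem}[Optimality]\label{opt}
For every $T>0$ there is $\e_T\in(0,1)$ such that, for each $h$ in $\mathcal B=\{h\in\mathcal H:\|h-1\|_\infty<\e_T\}$, the datum $\mu h$ has a bounded solution on $[0,T]$. For all $h$ in a residual subset of $\mathcal B$, this solution is not $C^s$, for any $s>4$, near any point $(t,x,v)$ with $(x,v)\in\Sigma^\perp$ and $\sigma(x,v)<t<T$.
\end{theorem}

\begin{remark}
Theorem \ref{main} needs no smallness of the data or of $T$, but it needs smoother data than \cite{KL,AL}. The generic H\"older exponent on $\Sigma^\perp$ is exactly $4$, and the condition $t>\sigma$ gives the two grazing particles time to arrive. We do not decide the endpoint $s=4$, and we do not claim that (ii) is optimal.
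\end{remark}

\subsection{A roadmap to the main theorems}

With $a=v'-v$ and $b=v''-v$, Carleman's representation reads
\begin{equation}\label{carl}
Q^+(f,g)(v)=2\iint\delta(\hat a\cdot\hat b)\frac{f(v')g(v'')}{|a||b|}\,dv'dv''
=2\iint_{\S^2\times\S^2}\delta(\eta_1\cdot\eta_2)\,\cX f(\eta_1)\,\cX g(\eta_2),
\end{equation}
where $\cX f(\eta)=\int_0^\infty f(v+\rho\eta)\rho\,d\rho$. The study of $Q^+$ through Radon-type transforms goes back to Lions \cite{L} and Wennberg \cite{W}.

\emph{Step 1 (Regularizing the collision angle).} We smooth the $\delta$ in \eqref{carl} at scale $1/\la$. The solution $F_\la$ of the resulting equation is conormal to $\Sigma$ and to the wall to every order, and each conormal derivative costs one factor $\la$ (Section \ref{s:con}). Hence $F$ is $C^{s-}$ off $\Sigma^+$ as soon as $F-F_\la=O(\la^{-s})$.

\emph{Step 2 (The error).} By stability, it is enough to bound the error made in $Q^+(F,F)$. This is a question at a single point $x$, with no derivative to estimate (Section \ref{s:err}). The equation is invariant under dilations of $v$. This confines $\eta_1,\eta_2$ to a $\la^{-1/2}$-neighbourhood of the circle $v^\perp$, which gains $\la^{-1}$. On that circle, $\cX F$ integrates a square-root singularity along rays tangent to a convex cone, so it has $\frac32$ derivatives in $L^2$. Each factor thus gains $\la^{-3/2}$, and the total is $\la^{-4}$. The gradient bound that starts the argument is proved in Section \ref{s:grad}.

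\emph{Step 3 (New singularities).} The singularities of the two factors meet exactly when $(x,v)\in\Sigma^\perp$. Near the vacuum, stationary phase shows that the quadratic term of the solution is not $C^4$ there. The solution is analytic in the datum, and the two-constants theorem carries the singularity to generic data near $\mu$ (Section \ref{s:opt}).

\begin{remark}
For the equation linearized at $\mu$, one factor in \eqref{carl} is smooth, so the error in Step 2 can be made smaller than any power of $\la$. The threshold $4$ is a nonlinear effect.
\end{remark}

\section{Preliminaries}

Throughout, $\zeta$ is a smooth even cutoff, equal to $1$ on $[-1,1]$ and supported in $(-2,2)$. Fix a large even integer $L$, and $\psi\in C_c^\infty(-\frac12,0)$ with $\int\psi=1$ and $\int c^j\psi(c)\,dc=0$ for $1\le j<L$. For $\la\ge1$ put $\psi_\la(c)=\la\psi(\la c)$, and define $Q_\la$ by \eqref{carl} with $\psi_\la$ in place of $\delta$. Put $Q_\infty=Q^+$.

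Each $Q_\la$ is symmetric, and commutes with translations and orthogonal maps of $v$. With $S=v\cdot\nabla_v$,
\begin{equation}\label{scal}
SQ_\la(f,g)=Q_\la(Sf,g)+Q_\la(f,Sg)+4Q_\la(f,g),\qquad S\nu(f)=\nu(Sf)+4\nu(f).
\end{equation}

\begin{lemma}[Kernel estimate]\label{ker}
If $0<\vartheta<\vartheta'$ and $|g|\le e^{-\vartheta'|v|^2}$, then
\[
e^{\vartheta|v|^2}\big(|Q_\la(h,g)|+|g\,\nu(h)|\big)\lesssim\int\frac{e^{-c|a|^2}}{|a|}\,e^{\vartheta|v'|^2}|h(v')|\,dv',
\]
uniformly in $\la\in[1,\infty]$ and locally uniformly in $\vartheta$. The same holds if $\psi$ is replaced by any bounded function supported in $[-\frac12,0]$.
\end{lemma}

\begin{proof}
On the support of the kernel $a\cdot b\le0$, so $|v'|^2+|v''|^2\ge|v|^2+|v''+a|^2$. Therefore
\[
\vartheta|v|^2-\vartheta|v'|^2-\vartheta'|v''|^2\le-c\,(|a|^2+|v''|^2).
\]
For $c_1\in[-\frac12,0]$, the measure $\delta(\hat a\cdot\hat b-c_1)\,db/|b|$ is comparable to area on a circular cone, and a Gaussian has bounded integral over such a cone. Integrate in $c_1$. The bound for $g\nu(h)$ is immediate.
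\end{proof}

Let $F$ be as in Theorem \ref{main} and fix $\vartheta_1\in(0,\vartheta_0)$. By Borel's construction, with $\e_k\to0$ fast enough, the functions
\[
\bar F=\sum_k\frac{t^k}{k!}\zeta(t/\e_k)F_k,\qquad \mathcal R=Q(\bar F,\bar F)-\p_t\bar F-v\cdot\nabla_x\bar F
\]
have all derivatives $O(e^{-\vartheta_1|v|^2})$, and $\mathcal R$ vanishes to infinite order at $t=0$. Both satisfy \eqref{spec}, since the $F_k$ do and hence, by the recursion, so do the $v\cdot\nabla_xF_k$. We extend $\mathcal R$ by zero to $t<0$.

Put $G=F-\bar F$, so that $|G|\le Me^{-\vartheta_1|v|^2}$ for some $M$. Choose $\Theta\in C_c^\infty(\mathbb C)$ with $\Theta(z)=z$ for $|z|\le M$, and define the truncation $\tilde h=e^{-\vartheta_1|v|^2}\Theta(e^{\vartheta_1|v|^2}h)$. Then $\tilde G=G$. For $\la\in[1,\infty]$, define $G^0=0$ and
\begin{equation}\label{iter}
\begin{gathered}
(\p_t+v\cdot\nabla_x+\nu^n)G^{n+1}=\cN^n,\\
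\nu^n=\nu(\bar F+\tilde G^n),\qquad
\cN^n=\mathcal R+Q_\la(\tilde G^n,2\bar F+\tilde G^n)-\bar F\nu(\tilde G^n),
\end{gathered}
\end{equation}
with the condition \eqref{spec} and $G^{n+1}=0$ for $t\le0$. For $\la=\infty$, $G$ is a fixed point of this scheme.

By induction, $G^n$, $\nu^n$ and $\cN^n$ are continuous and satisfy \eqref{spec}. Since $|\nu^n|\lesssim\jv$, Lemma \ref{ker} gives
\begin{equation}\label{zero}
|G^n|+|\cN^n|\lesssim e^{-\vartheta|v|^2}\quad\text{for every }\vartheta<\vartheta_1,\text{ uniformly in }n,\la .
\end{equation}

We use Gaussian weights that decrease in time, as in \cite{GKTT1,KL}. For an affine strictly decreasing function $\vartheta:[0,T]\to(0,\vartheta_1)$ and numbers $m\ge0$, $0\le\gamma<3$, $\varpi\ge1$, put
\begin{equation}\label{norm}
\|h\|=\sup\ e^{-\varpi t+\vartheta(t)|v|^2}\jx^{-m}r^\gamma\,|h(t,x,v)| .
\end{equation}
If $|g|\lesssim e^{-\vartheta'|v|^2}$ with $\vartheta'>\vartheta(0)$, then
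\begin{equation}\label{absorb}
\|Q_\la(h,g)\|+\|g\nu(h)\|\lesssim\|h\|,\qquad
\Big\|\int_0^te^{C\jv(t-s)}|h|(s,X(s),V(s))\,ds\Big\|\lesssim\frac{\|h\|}\varpi,
\end{equation}
with constants independent of $\varpi$ and $\la$. The first bound follows from Lemma \ref{ker}, because $\int|a|^{-1}e^{-c|a|^2}r(v')^{-\gamma}dv'\lesssim r(v)^{-\gamma}$. For the second, $\langle X(s)\rangle\le e^{|v|(t-s)}\jx$, and the decrease of $\vartheta$ absorbs any factor $e^{C\jv(t-s)}$.

\begin{lemma}[Stability]\label{stab}
The iterates converge uniformly to a function $G_\la$, and $G_\infty=G$. In particular $F$ is continuous. For $F_\la=\bar F+G_\la$, in each norm \eqref{norm} with $\varpi$ large,
\[
\|F-F_\la\|\lesssim\|\mathcal E_\la\|,\qquad \mathcal E_\la=(Q^+-Q_\la)(F,F)-(Q^+-Q_\la)(\bar F,\bar F).
\]
\end{lemma}

\begin{proof}
Truncation is pointwise Lipschitz. So by \eqref{zero} and \eqref{absorb}, the map $G^n\mapsto G^{n+1}$ is a contraction for large $\varpi$. The function $G$ is a fixed point of this map up to the source $\mathcal E_\la$.
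\end{proof}

We write $h=O_*(K)$ if, for every $\vartheta<\vartheta_1$, there are $C$ and $m$ independent of $n$ and $\la$ such that $|h|\le CK\jx^me^{-\vartheta|v|^2}$.

\section{Geometric Lemmas}

Let $\cP$ be the algebra of smooth functions on $\overline\O\times\S^2$ each of whose derivatives is bounded by a power of $\jx$. Put $\p_\ell=\omega\cdot\nabla_x$. Fix $\e_0\in(0,1)$ with $\min\xi<-3\e_0$.

\begin{lemma}\label{geo}
The functions $\ell,\phi,u$ belong to $\cP$, and $\xi=\phi+u^2$. Moreover $u/\ell\sim1$, $\p_\ell u\sim1$, $\p_\ell\phi=0$, and
\begin{equation}\label{grads}
\nabla_x\phi=\nabla\xi(y),\qquad\nabla_\omega\phi=-\ell\,\nabla\xi(y),\qquad\nabla_\omega u=\frac\ell{2u}\nabla\xi(y).
\end{equation}
In particular $|\nabla_\omega u|\sim1$ where $|\phi|\le2\e_0$, and for every $h\ge0$,
\begin{equation}\label{coarea}
\int_{\{|\phi|\le2\e_0\}}h(u)\,d\omega\lesssim\int_\R h(u)\,du .
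\end{equation}
\end{lemma}

\begin{proof}
Apply the implicit function theorem to $\omega\cdot\nabla\xi(x-\ell\omega)=0$. Taylor's formula gives $u=\ell\,\big(\int_0^1(1-s)\,\omega\cdot\nabla^2\xi(y+s\ell\omega)\omega\,ds\big)^{1/2}$, and \eqref{grads} follows by differentiating the minimum.

For $c\neq0$, the level set $\{u=c\}$ bounds the cone of directions in which the convex body $\{\xi\le\xi(x)-c^2\}$ is seen from $x$, or the opposite cone. It is therefore a convex spherical curve, of length at most $2\pi$. The coarea formula gives \eqref{coarea}.
\end{proof}

\begin{lemma}[Trajectories]\label{traj}
Put $\alpha=\min\{1,|\phi|\}^{1/2}$. Off $\Sigma$, for $s$ other than the bounce time and $|\delta x|+|\delta v|/|v|\le1$,
\[
|\delta X(s)|+|\delta V(s)|/|v|\lesssim(1+|v|(t-s))^2\,\alpha^{-1}.
\]
If $\delta x=0$, then $\alpha^{-1}$ may be replaced by $1+\sqrt{\xi(x)}/\alpha$. Also, on each trajectory $\xi(X(s))\gtrsim|v|^2(s-s_0)^2$ for some $s_0\in\R$.
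\end{lemma}

\begin{proof}
Let $s_0$ be the time of the bounce, or of the least value of $\xi$ if there is no bounce. The last claim is then uniform convexity.

The first two claims are clear if there is no bounce in $[s,t]$. Otherwise the bounce is at $x_b=x-\ell_b\omega$, with $\ell_b\le|v|(t-s)$ and $\ell_b\lesssim\sqrt{\xi(x)}$. There $\omega\cdot\nabla\xi=2u\p_\ell u\sim\alpha$. Differentiating $\xi(x_b)=0$ gives
\[
|\delta\ell_b|+|\delta x_b|\lesssim(|\delta x|+\ell_b|\delta\omega|)/\alpha.
\]
Insert this in $V(s)=R_{x_b}v$ and $X(s)=x_b-(|v|(t-s)-\ell_b)R_{x_b}\omega$.
\end{proof}

Let $\cV$ be the set of vector fields $U$ on $\overline\O\times\S^2$ with coefficients in $\cP$ such that $U\xi\in\xi\cP$ and $U\phi\in\phi\cP$. It is a Lie algebra and a $\cP$-module. Vector fields act on functions of $(x,v)$ with $|v|$ held fixed. A field with coefficients in $\cP$ is \emph{liftable} if its $x$-component does not depend on $\omega$, and \emph{vertical} if that component vanishes.

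\begin{lemma}[Generators]\label{gen}
There are finitely many fields $Y_j\in\cV$, weights $q_j\in\{1,\jx^{-1}\}$ and liftable fields $D_k\in\cV$ with the following properties.
\begin{enumerate}
\item[(i)] The $Y_j$ generate $\cV$, and $[\p_\ell,Y_j]\in\cP\p_\ell$.
\item[(ii)] Modulo vertical fields in $\cV$, each $q_jY_j$ is a combination of the $D_k$, and each $D_k$ is a combination of the $q_jY_j$. The coefficients are bounded and lie in $\cP$.
\item[(iii)] On $\p\O\times\S^2$, the reflection maps each $Y_j$ to a smooth combination of the $Y_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Put $\zeta_0=\zeta(\phi/\e_0)$ and $\mathsf N=\zeta_0|\nabla\xi(y)|^{-2}\nabla\xi(y)\cdot\nabla_x$, so that $\mathsf N\phi=\zeta_0$. Let $K_1,\dots,K_6$ be the infinitesimal translations and rotations, the latter acting on both $x$ and $\omega$. The fields
\[
Y_0'=\phi\mathsf N,\qquad Y_j'=K_j-(K_j\phi)\mathsf N\quad(1\le j\le6)
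\]
commute with $\p_\ell$ and satisfy $Y_j'\phi=c_j\phi$ with $c_j\in\cP$. Since $\p_\ell u\ne0$, we can add to $Y'_j$ a compactly supported multiple of $\p_\ell$ so that the sum $Y_j$ satisfies $Y_ju=c_ju/2$ near the wall. Then $Y_j\xi=c_j\xi$ there, so $Y_j\in\cV$. Put also $Y_7=\frac\xi{1+\xi}\p_\ell$.

Any $U\in\cV$ can be written as $\sum a_jK_j$ with $a_j\in\cP$, and then $U=\sum a_jY_j'+(U\phi/\phi)Y_0'$. So $U$ differs from a combination of $Y_0,\dots,Y_6$ by a field $b\,\p_\ell\in\cV$. Tangency to the wall forces $b=0$ there, so $b\,\p_\ell\in\cP Y_7$.

(ii) Choose finitely many fields $A_k(x)$ that generate the fields on $\overline\O$ tangent to the wall, each equal to some $\p_{x_i}$ or to $0$ for large $|x|$. Write $A_k\xi=a_k\xi$ and put
\[
D_k=A_k+\zeta_0\,\frac{a_ku/2-A_ku}{|\nabla_\omega u|^2}\,\nabla_\omega u\cdot\nabla_\omega .
\]
Where $\zeta_0=1$ we have $D_k\phi=a_k\phi$, so $D_k\in\cV$. Take $q_j=\jx^{-1}$ for the three rotations and $q_j=1$ otherwise. The $x$-components of the $q_jY_j$ are bounded and tangent to the wall, which gives the first statement.

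The second follows from (i) for bounded $x$. For large $|x|$ and $\zeta_0=0$, the translations are among the $Y_j$. For large $|x|$ and $|\phi|\le3\e_0$, the point $y$ is bounded. The $x$-components of the weighted rotations and of $Y_7$ are then $e_i\times\hat x$ and $\pm\hat x$, up to $O(1/|x|)$, and these span $\R^3$ uniformly.

(iii) On the wall $\phi=-u^2$. So the restrictions of the fields in $\cV$ are exactly the smooth fields tangent to $\{u=0\}=\{\omega\cdot n=0\}$. (To extend a field with $Uu=cu$, keep this relation and impose $U\xi=2c\xi$.) The reflection is a diffeomorphism that preserves $\{u=0\}$. Now use (i).
\end{proof}

\section{First Derivatives}\label{s:grad}

The following estimate is a variant of the nonlocal-to-local estimates of \cite{GKTT1,KL}. As in \cite{AL}, the loss near the wall is integrated along the trajectory. We include a proof because we need the second bound, on an arbitrary time interval.

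\begin{proposition}\label{grad}
Write $\mathfrak Dh=|\nabla_xh|+|v||\nabla_vh|$. For every $\vartheta<\vartheta_1$,
\[
\mathfrak DF\lesssim\alpha^{-1}r^{-2/5}e^{-\vartheta|v|^2},\qquad
|v||\nabla_vF|\lesssim\big(1+\sqrt{\xi}/\alpha\big)r^{-2/5}e^{-\vartheta|v|^2}.
\]
\end{proposition}

\begin{proof}
Take $\la=\infty$ in \eqref{iter}, and $m=0$, $\gamma=\frac25$ in \eqref{norm}. Suppose that $G^n$ is locally Lipschitz off $\Sigma\cup\{v=0\}$ and that $K_n=\|\alpha\,\mathfrak DG^n\|$ is finite. Being continuous, $G^n$ then lies in $W^{1,1}_{\rm loc}$ in $(x,v)$.

Derivatives pass through $Q^+$ and $\nu$ by the Leibniz rule, and $|v|\lesssim\langle a\rangle|v'|/r(v')$. Fix $\vartheta'\in(\vartheta(0),\vartheta_1)$ and put $E^n=\mathfrak D\cN^n+e^{-\vartheta'|v|^2}\mathfrak D\nu^n$. Lemma \ref{ker} gives
\[
e^{-\varpi t+\vartheta(t)|v|^2}E^n\lesssim(1+K_n)\int\frac{e^{-c|a|^2}\,dv'}{|a|\,\alpha(x,v')\,r(v')^{7/5}}\lesssim(1+K_n)\jv^{6/5}(1+\xi^{-1/5}).
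\]
The last step is H\"older's inequality with exponents $\frac52$ and $\frac53$, together with the following consequence of \eqref{coarea}:
\[
\int_{\S^2}\alpha^{-5/3}d\omega\lesssim1+\int_\R|\xi-u^2|^{-5/6}du\lesssim1+\xi^{-1/3}.
\]

Now differentiate $G^{n+1}=\int_0^te^{-\int_s^t\nu^n}\cN^n\,ds$, where the integrals follow the trajectory. The moving bounce time contributes nothing, because $\nu^n$ and $\cN^n$ satisfy \eqref{spec}. By \eqref{zero} and Lemma \ref{traj},
\[
\alpha\,\mathfrak DG^{n+1}\lesssim\int_0^te^{C\jv(t-s)}E^n(s,X(s),V(s))\,ds .
\]
Put $\tau=(\varpi+c|v|^2)^{-1}$. The last part of Lemma \ref{traj} gives
\[
\jv^{6/5}\int_0^te^{-(t-s)/\tau}\big(1+\xi(X(s))^{-1/5}\big)ds\lesssim\jv^{6/5}\big(\tau+|v|^{-2/5}\tau^{3/5}\big)\lesssim\varpi^{-1/5}r^{-2/5}.
\]
Hence $K_{n+1}\le C\varpi^{-1/5}(1+K_n)$, and $K_n$ is bounded if $\varpi$ is large. Repeating the last step with $\delta x=0$ gives the second bound. Both bounds pass to the limit $n\to\infty$.
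\end{proof}

\section{Conormal Estimates for the Regularized Equation}\label{s:con}

We write $U^J=U_1\cdots U_N$ for a product of $|J|=N$ vector fields.

\begin{lemma}[Commutation with $Q_\la$]\label{comm}
Let $\la<\infty$ and let $U^J$ be a product of $N\ge1$ liftable fields. Suppose that $U^{J'}f$ and $U^{J'}g$ are $O_*(\la^{|J'|})$ for every subproduct with $|J'|<N$. Then
\begin{equation}\label{comm1}
U^JQ_\la(f,g)=Q_\la(U^Jf,g)+Q_\la(f,U^Jg)+O_*(\la^N).
\end{equation}
If $U_1$ is vertical, then $U^JQ_\la(f,g)$ and $Q_\la(U^Jf,g)$ are both $O_*(\la^N)$. The same statements hold for $\nu(f)$, with errors $O(\la^N\jx^m\jv^m)$.
\end{lemma}

\begin{proof}
A liftable field is $U=A(x)\cdot\nabla_x+B(x,v)\cdot\nabla_v$, with $B$ homogeneous of degree one in $v$, and hence Lipschitz in $v$. Let it act on all three velocities:
\[
\mathbf U=A\cdot\nabla_x+B(x,v)\cdot\nabla_v+B(x,v')\cdot\nabla_{v'}+B(x,v'')\cdot\nabla_{v''}.
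\]
Changing the variables $v',v''$ by the flow of $U$, we get for a kernel $k$
\[
U\!\iint kfg=\iint k\,(Uf\,g+f\,Ug)+\iint\big(\mathbf Uk+k\operatorname{div}B(v')+k\operatorname{div}B(v'')\big)fg .
\]

Let $\mathcal A$ be the algebra generated by the functions
\[
h(x,\hat v'),\qquad h(x,\hat v''),\qquad\frac{H(x,v')-H(x,v)}{|a|},\qquad\frac{H(x,v'')-H(x,v)}{|b|},
\]
where $h\in\cP$ and $H\in|v|\cP$. Its elements are bounded by powers of $\jx$, and it contains the components of $\hat a$ and $\hat b$. We have $\mathbf U|a|\in|a|\mathcal A$, and
\[
\mathbf U\big(H(x,v')-H(x,v)\big)=UH(x,v')-UH(x,v),
\]
and similarly for $b$ and $v''$. So $\mathbf U\mathcal A\subset\mathcal A$. By induction, $U^JQ_\la(f,g)$ is a sum of terms
\begin{equation}\label{terms}
\iint\frac{\la^{1+j}\psi^{(j)}(\la\,\hat a\cdot\hat b)}{|a||b|}\ \mathfrak c\ U^{J'}f(v')\,U^{J''}g(v'')\,dv'dv'',
\end{equation}
with $\mathfrak c\in\mathcal A$ and $j+|J'|+|J''|\le N$. The only terms with $N$ derivatives on one function are the two displayed in \eqref{comm1}. Lemma \ref{ker} bounds the others.

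Let $U_1$ be vertical. Write \eqref{terms} for $U_2\cdots U_N$ and apply $U_1$ directly to the kernel. This costs a factor $\la\jx^m|v|(|a|^{-1}+|b|^{-1})$. In $Q_\la(U^Jf,g)$, integrate $U_1$ by parts in $v'$. This costs $\la\jx^m(1+|v'|/|a|)$. Since $|a|^{-2}$ is locally integrable, Lemma \ref{ker} gives $O_*(\la^N)$ in both cases. The proof for $\nu$ is the same, with the kernel $|a|$.
\end{proof}

Let $Z^k$ denote any product of $k$ fields from $\{\p_t,\ S-t\p_t\}$. These fields commute with $\cV$. By \eqref{scal}, they pass through $Q_\la$ and $\nu$ at no cost in $\la$.

\begin{proposition}\label{con}
For every $k$ and every product $U^J$ of $N$ fields in $\cV$,
\[
Z^kU^JG_\la=O_*(\la^N).
\]
For $N=0$ this includes $\la=\infty$. In particular $S^kF=O_*(1)$ for every $k$.
\end{proposition}

\begin{proof}
We prove the bound for $G^n$, uniformly in $n$, by induction on $N$ and, for fixed $N$, on $k$. The case $N=k=0$ is \eqref{zero}. By Lemma \ref{gen}(i), it suffices to bound
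\[
H^n=\sum q^J|Z^kY^JG^n|,
\]
where the sum runs over all products with the given $k$ and $N$, and $q^J$ is the product of the weights $q_j$. We use \eqref{norm} with $\gamma=0$, $m$ large and $\vartheta(T)$ arbitrarily close to $\vartheta_1$.

The differentiations below are justified by induction on $n$. Indeed the $Y_j$ are tangent to the wall and to $\Sigma$, and off $\Sigma$ the trajectories meet the wall transversally.

\textbf{Step 1. The sources.} By the chain rule,
\[
|Z^kY^J\tilde G^n|\le C|Z^kY^JG^n|+O_*(\la^N).
\]
The powers of $e^{\vartheta_1|v|^2}$ that come from the truncation are compensated, because the exponent in the definition of $O_*$ is arbitrarily close to $\vartheta_1$.

By Lemma \ref{gen}(ii), and up to shorter products, $q^JY^J$ is the sum of two parts. The first is a combination of products $D^{J'}$ with bounded coefficients. The second consists of products of liftable fields that begin with a vertical field. Apply this to $\cN^n$ and $\nu^n$. By Lemma \ref{comm}, the second part is of order $\la^N$, and in the first part $D^{J'}$ passes inside $Q_\la$ and $\nu$.

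Inside, we use Lemma \ref{gen}(ii) in the other direction, and Lemma \ref{comm} again disposes of the vertical fields. What remains has the form $Q_\la(h,g)$ or $g\nu(h)$, with bounded coefficients. Here $|h|\lesssim H^n+O_*(\la^N)$, and $g$ is one of $\bar F$, $\tilde G^n$, $G^{n+1}$. By \eqref{zero} and \eqref{absorb},
\begin{equation}\label{src}
\|q^JZ^kY^J\cN^n\|+\|G^{n+1}q^JZ^kY^J\nu^n\|\lesssim\|H^n\|+\la^N .
\end{equation}

\textbf{Step 2. Transport.} Put $\mathcal T=\p_t+v\cdot\nabla_x$. We have $[\mathcal T,S-t\p_t]=-\mathcal T$ and $[\mathcal T,Y_j]\in\cP\,v\cdot\nabla_x$. Also
\[
v\cdot\nabla_xG^{n+1}=\cN^n-\nu^nG^{n+1}-\p_tG^{n+1}.
\]
So every commutator term is covered by the induction hypothesis, and
\[
(\mathcal T+\nu^n)Z^kY^JG^{n+1}=Z^kY^J\cN^n-G^{n+1}Z^kY^J\nu^n+O_*(\la^N).
\]
Integrate along the trajectory, starting from zero data. The weight $q^J$ changes by at most $e^{N|v|(t-s)}$. At the single bounce, Lemma \ref{gen}(iii) bounds the outgoing value of $H^{n+1}$ by a constant times the incoming value, plus $O_*(\la^N)$. By \eqref{absorb} and \eqref{src},
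\[
\|H^{n+1}\|\le C\varpi^{-1}\|H^n\|+C\la^N .
\]
Take $\varpi$ large and let $n\to\infty$.
\end{proof}

\begin{corollary}\label{smooth}
On compact subsets of the set in Theorem \ref{main}(i), the derivatives of $F_\la$ of order $N$ are $O(\la^N)$.
\end{corollary}

\begin{proof}
Off $\Sigma$, the fields $Z$ and $\cV$ span all directions. It remains to treat the upstream half of $\Sigma$, which is covered by the sets $\mathcal U_\delta=\{u<-\delta,\ \xi>\delta\}$, $\delta>0$.

Enlarge $\cV$ by all fields with coefficients in $\cP$ that are supported in some $\mathcal U_\delta$. The result is a Lie algebra, generated as a module by the $D_k$ and its vertical fields. We claim that Proposition \ref{con} holds for it, and argue by induction on $N$.

Let $\cN$ and $\nu$ be the limits of $\cN^n$ and $\nu^n$. Up to shorter products, a product of length $N$ is a combination of products of the $D_k$ and of products that begin with a vertical field. Applied to $\cN$ or $\nu$, the former are of order $\la^N$ by Proposition \ref{con} and \eqref{comm1}. So are the latter, by Lemma \ref{comm} and the induction hypothesis. Thus all derivatives of order $N$ of $\cN$ and $\nu$ are controlled on $\mathcal U_\delta$.

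Backward trajectories from $\mathcal U_\delta$ are straight and stay in $\mathcal U_\delta$. So Duhamel's formula gives the same control for $G_\la$. This proves the claim, since a product that contains a new field is supported in some $\mathcal U_\delta$.
\end{proof}

\section{The Regularization Error}\label{s:err}

Fix a small $\e>0$ and take $L\ge20/\e$. Fix $(t,x)$ with $x\in\O$, fix $v\ne0$, and put $f=F(t,x,\cdot)$. We write $A\lessapprox B$ for $A\le C\jx^m\jv^m\la^{C_0\e}B$, where $C_0$ is an absolute constant and $C,m$ may depend on $\e$.

Let $\Psi=\psi_2-\psi$ and $\Psi_\la=\la\Psi(\la\,\cdot)$. By the moment conditions, $\Psi$ is the $L$-th derivative of a function in $C_c^\infty(-\frac12,0)$. Define
\[
I_\la(A,B)=\iint_{\S^2\times\S^2}\Psi_\la(\eta_1\cdot\eta_2)A(\eta_1)B(\eta_2),\qquad
I_\la=I_\la(\cX f,\cX f).
\]
Then $2I_\la=(Q_{2\la}-Q_\la)(f,f)(v)$.

\begin{proposition}\label{key}
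Put $\delta=\la^\e\max\{\la^{-1/2},(\la r)^{-1}\}$, where $r=r(v)$.
\begin{enumerate}
\item[(i)] $|I_\la|\lessapprox\la^{-2}\delta$.
\item[(ii)] Let $0<s\le3$, and suppose that for all $\kappa\ge1$ and all $v'$,
\begin{equation}\label{hyp}
|F-F_\kappa|(t,x,v')\lesssim\jx^m\kappa^{-s}r(v')^{-2}e^{-c|v'|^2}.
\end{equation}
If $r\ge\la^{-1/2}$, then $|I_\la|\lessapprox\la^{-1-s}r^{-2}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $|I_\la|\lessapprox1$ trivially, we may assume that $\la$ exceeds any fixed power of $2\jx$.

\textbf{Step 1. Smoothing.} Put $d=\min\{1,||u|-\sqrt\xi|\}$. Since $|\phi|\ge d\sqrt\xi$, Proposition \ref{grad} gives
\[
|v'||\nabla f(v')|\lessapprox d^{-1/2}r(v')^{-2/5}e^{-c|v'|^2}.
\]
Near $\{d=0\}$ we have $|\nabla_\omega u|\sim1$. So the mean of $d^{-1/2}$ over a spherical cap of radius $h\le\la^{-20}$ is $\lessapprox(d+h)^{-1/2}$, with $d$ taken at the centre. By Morrey's lemma, $f$ is $C^{1/2}$ in $\hat v'$ at these scales.

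Replace $f$ by its average over the rotations within $\la^{-20}$ of the identity. This changes $f$ by $\lessapprox\la^{-10}r(v')^{-2/5}e^{-c|v'|^2}$, and $I_\la$ by $\lessapprox\la^{-10}$. The bounds on $S^kf$ are unchanged, \eqref{hyp} persists with $\lessapprox$ for $\kappa\le\la$, and now
\begin{equation}\label{gradf}
|v'||\nabla f(v')|\lessapprox(d+\la^{-20})^{-1/2}r(v')^{-2/5}e^{-c|v'|^2}.
\end{equation}
By \eqref{coarea}, $\int\langle v'\rangle^4|\nabla f|^2dv'\lessapprox1$. Since $|\nabla_\eta\cX f|\le\int\rho^2|\nabla f|\,d\rho$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{H1}
\|\cX f\|_{H^1(\S^2)}\lessapprox1 .
\end{equation}

Write $c=\eta_1\cdot\eta_2$, so that $|c|\le1/\la$ on the support of the kernel. The field $(\eta_2-c\eta_1)\cdot\nabla_{\eta_1}$ maps $c$ to $1-c^2$. Integrate by parts once with it and once with its analogue in $\eta_2$. Schur's test and \eqref{H1} give $|I_\la|\lessapprox\la^{-2}$. This proves (i) if $\delta>\frac1{10}$. From now on $\delta\le\frac1{10}$.

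\textbf{Step 2. Localization near $v^\perp$.} Put $z=\hat v\cdot\eta$, $P=\nabla_\eta z\cdot\nabla_\eta$ and $\cX_kf=\int_0^\infty f(v+\rho\eta)\rho^kd\rho$. From $v\cdot\nabla f=Sf-\rho\p_\rho f$ we get
\[
P\cX_kf=|v|^{-1}\cX_{k+1}\big(Sf+(k+2)f\big)+(k+1)z\,\cX_kf .
\]
So $|P^j\cX f|\lesssim\jx^m\jv^mr^{-j}$, by Proposition \ref{con}.

Let $P_2$ denote $P$ acting on $\eta_2$, and put $z_i=\hat v\cdot\eta_i$. Then $P_2c=z_1-z_2c$. Where $|z_1|\ge\delta$, this has size at least $\delta/2$, and $|P_2^jc|\lesssim|P_2c|$ for all $j\ge1$. Each integration by parts with $P_2$ therefore gains
\[
\frac1{\la\delta}\Big(\frac1r+\frac1\delta\Big)\le2\la^{-\e},
\]
even in the presence of a cutoff in $z_2$ at scale $\delta$. The same holds with the indices exchanged. After $L$ steps we find that, up to an error $\lessapprox\la^{-10}$, both factors in $I_\la$ may be multiplied by $\zeta(z/\delta)$.

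Use spherical coordinates $\eta=(\beta,\chi)$ with pole $\hat v$, so that $z=\cos\beta$. On the strip $|z|\le2\delta$, for fixed $\beta_1$ and $\beta_2$, the kernel is a function of $\chi_1-\chi_2$. On its support $\cos(\chi_1-\chi_2)=O(\delta^2)$, so $|\p_{\chi_1}c|\sim1$. Its Fourier coefficients are therefore $O(w_n)$, where $w_n=\min\{1,\langle n\rangle/\la\}^L$. For a function $A(\chi)$ put $[A]^2=\sum_nw_n|\hat A(n)|^2$. Then
\begin{equation}\label{strip}
\big|I_\la\big(\zeta(\tfrac z\delta)A,\zeta(\tfrac z\delta)B\big)\big|\lesssim\int_{|z|\le2\delta}[A]\,d\beta\int_{|z|\le2\delta}[B]\,d\beta,
\end{equation}
and $[A]\lesssim\la^{-j}\|A\|_{H^j_\chi}$ for $0\le j\le L/2$. By \eqref{H1},
\begin{equation}\label{half}
\int_{|z|\le2\delta}[\cX f]\,d\beta\lessapprox\delta^{1/2}\la^{-1}.
\end{equation}
This proves (i). In the rest of the proof $r\ge\la^{-1/2}$, so $\delta=\la^{\e-1/2}$, and $\eta$ lies in the strip.

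\textbf{Step 3. Rays transversal to $\Sigma$.} The direction of $v'=v+\rho\eta$ has spherical coordinates $(\varphi,\chi)$ with $0<\varphi<\beta$. By the law of sines,
\begin{equation}\label{polar}
\cX h=\frac1{|v|\sin^2\beta}\int_0^\beta|v'|^3h(v')\sin\varphi\,d\varphi,\qquad|v'|=\frac{|v|\sin\beta}{\sin(\beta-\varphi)} .
\end{equation}
Regard $u$ and $\phi$ as functions of $(\varphi,\chi)$, and put $\tau=\p_\varphi u$ and $\varrho^2=\phi^2+\tau^2$.

Let $g(\varphi,\chi)$ be supported in $\{\varrho\ge\delta_1\}$, with $|\p^jg|\lesssim\jx^m\delta_1^{-j}$. Suppose that $\kappa\le\la$ and
\begin{equation}\label{cost}
\delta_1^{-1}(\kappa+r^{-1}+\delta_1^{-1})\lesssim\la^{1-\e}.
\end{equation}
We claim that $\cX(gf)=A^\flat+A^\sharp$, where
\begin{equation}\label{trans}
|\p_\chi^jA^\flat|\lessapprox r^{-1}\la^{(1-\e)j}\quad(j\le L),\qquad|A^\sharp|\lessapprox\kappa^{-s}.
\end{equation}
In particular $[\cX(gf)]\lessapprox\kappa^{-s}+\la^{-9}$.

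Take $A^\flat=\cX(gF_\kappa)$. On the strip $|v'|\gtrsim\max\{|v|,\rho\}$, so \eqref{hyp} gives $|A^\sharp|\lessapprox\kappa^{-s}(1+\log\frac1r)$, as required.

For $A^\flat$, let $\mathsf J=(\sin\varphi)^{-1}(\tau\p_\chi-\p_\chi u\,\p_\varphi)$. This is the Hamiltonian field of $u$ on $\S^2$, so it belongs to $\cV$. Since $\p_\chi$ is an infinitesimal rotation, $\phi\p_\chi\in\cV$ as well. We have the identity
\[
\p_\chi=\frac\phi{\varrho^2}\,(\phi\p_\chi)+\frac{\tau\sin\varphi}{\varrho^2}\,\mathsf J+\frac{\tau\,\p_\chi u}{\varrho^2}\,\p_\varphi .
\]
On the support of $g$ the coefficients have size $\delta_1^{-1}$, and each derivative of them costs $\delta_1^{-1}$. The first two fields cost $\kappa$ when they act on $F_\kappa$, by Proposition \ref{con}.

Along the ray, $\p_\varphi=\frac d{d\varphi}-\cot(\beta-\varphi)S$, and we integrate $\frac d{d\varphi}$ by parts in \eqref{polar}. There is no boundary term, because $\p_\chi u=0$ at $\varphi=0$ and $F_\kappa$ decays as $\varphi\to\beta$. The factor $\cot(\beta-\varphi)$ is $O(|v'|/r)$, each derivative of it costs as much, and $S$ costs nothing. So each $\p_\chi$ costs the left side of \eqref{cost}. This proves \eqref{trans}.

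\textbf{Step 4. Points near the wall.} Let $\Pi_\chi$ be the plane through $x$ spanned by the directions $(\varphi,\chi)$, $0\le\varphi\le\pi$, and let $e_\chi$ be its unit normal. The point $y=y(x,\hat v')$ lies in $\Pi_\chi$, and $\nabla\xi(y)\perp\hat v'$. By \eqref{grads},
\begin{equation}\label{tang}
\text{the component of $\nabla\xi(y)$ along $\Pi_\chi$ has size comparable to $|\tau|$.}
\end{equation}
If $\xi(x)$ and $\varrho$ are small, then so is $|y-x|\sim|u|$. Hence there is $d_0>0$, depending only on $\O$, such that $\xi(x)\le d_0$ and $\varrho\le d_0$ imply $|n(x)\cdot e_\chi|>0.95$.

Suppose that $\xi(x)\le d_0$. Choose a cutoff $g(\chi)$ equal to $1$ where $|n(x)\cdot e_\chi|\le0.9$ and to $0$ where $|n(x)\cdot e_\chi|\ge0.95$. On the support of the localized kernel, $e_{\chi_1}$ and $e_{\chi_2}$ are almost orthogonal. So $(1-g(\chi_1))(1-g(\chi_2))=0$ there, and $I_\la$ splits into two terms, each of which has a factor $g\cX f$.

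Step 3, with $\delta_1=d_0$ and $\kappa=\la^{1-\e}$, gives $[g\cX f]\lessapprox\la^{-s}$. The other factor satisfies \eqref{half}. By \eqref{strip},
\[
|I_\la|\lessapprox\delta\la^{-s}\cdot\delta^{1/2}\la^{-1},
\]
which is better than (ii).

\textbf{Step 5. Points away from the wall.} Suppose that $\xi(x)\ge d_0$, and put $\Gamma=\zeta(\varrho^2/\delta^2)$. Write
\[
\cX f=\cX((1-\Gamma)f)+\cX(\Gamma f),\qquad\p_\chi\cX(\Gamma f)=\cX(f\p_\chi\Gamma)+A_1,\qquad A_1=\cX(\Gamma\p_\chi f).
\]
Step 3 applies with $\delta_1=\delta$ and $\kappa=\la^{1/2}$, both to $g=1-\Gamma$ and to $g=\delta\p_\chi\Gamma$. The zeroth Fourier mode is negligible, since $w_0=\la^{-L}$. For the other modes we divide the second identity by $in$. As $\la\delta\ge1$, we obtain
\begin{equation}\label{A1}
[\cX f]\lessapprox\la^{-s/2}+\la^{-1}\|A_1\|_{L^2_\chi}.
\end{equation}

It remains to bound $A_1$. Since $d\gtrsim\min\{1,|\phi|/\jx\}$, \eqref{gradf} and \eqref{polar} give
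\[
|A_1(\chi)|\lessapprox\frac1r\int_{\{\varrho\le2\delta\}}\frac{\sin^2\varphi\,d\varphi}{(|\phi|+\la^{-20})^{1/2}} .
\]
Let $y_\chi$ minimize $\xi$ on $\Pi_\chi$, and put $\phi_0(\chi)=\xi(y_\chi)$. By \eqref{tang} and uniform convexity,
\[
|\tau|\sim|y-y_\chi|\sim(\phi-\phi_0)^{1/2}.
\]
On $\{\varrho\le2\delta\}$ we thus have $\phi-\phi_0\lesssim\delta^2$ and $|\phi_0|\lesssim\delta$. There we also have $|\ell|\sim|u|\gtrsim1$, so $|\p_\varphi\phi|=2|u\tau|\gtrsim(\phi-\phi_0)^{1/2}$.

In the plane $\Pi_\chi$, at most two lines through $x$ are tangent to a given level curve of $\xi$. So $\phi$ takes each value at most twice, and
\[
\int_{\{\varrho\le2\delta\}}\frac{d\varphi}{(|\phi|+\la^{-20})^{1/2}}
\lesssim\int_0^{C\delta^2}\frac{dh}{h^{1/2}(|\phi_0+h|+\la^{-20})^{1/2}}
\lessapprox\min\Big\{1,\frac\delta{|\phi_0|^{1/2}}\Big\}.
\]

The planes $\Pi_\chi$ turn about the axis $x+\R v$. Hence $|\phi_0'|$ equals $|\nabla\xi(y_\chi)|\sim1$ times the distance from $y_\chi$ to the axis. The distance from $y$ to the axis is $|\ell|\sin\varphi$. Therefore $\sin\varphi\lesssim|\phi_0'|+\delta$, and so $\sin^4\varphi\lesssim|\phi_0'|+\delta^2$.

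At most two planes through the axis are tangent to a given level surface of $\xi$. So $\phi_0$ takes each value near $0$ at most four times, and
\[
\|A_1\|_{L^2_\chi}^2\lessapprox\frac1{r^2}\int_{\{|\phi_0|\lesssim\delta\}}(|\phi_0'|+\delta^2)\min\Big\{1,\frac{\delta^2}{|\phi_0|}\Big\}d\chi\lessapprox\frac{\delta^2}{r^2}.
\]
Since $s\le3$, \eqref{A1} gives $[\cX f]\lessapprox\la^{-s/2}r^{-1}$. By \eqref{strip}, $|I_\la|\lessapprox\delta^2\la^{-s}r^{-2}$, which is (ii).
\end{proof}

\section{Regularity Estimate: Proof of the Main Theorem}

\begin{proof}[Proof of Theorem \ref{main}]
\textbf{Step 1. From $I_\la$ to $F-F_\la$.} Suppose that $|I_\la|\lessapprox\la^{-s}r^{-\gamma}$ for all $\la\geq1$, with $2\le s\le4$ and $\gamma<3$. Since $F$ is continuous, $Q_\la(F,F)\to Q^+(F,F)$ pointwise. Summing over the scales $2^j\la$, we get the same bound for $(Q^+-Q_\la)(F,F)$. Since $\cX\bar F$ is smooth, integration by parts gives $|(Q^+-Q_\la)(\bar F,\bar F)|\lessapprox\la^{-4}$.

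We also have $|\mathcal E_\la|\lesssim e^{-c|v|^2}$, by Lemma \ref{ker}. Take the geometric mean of the two bounds on $\mathcal E_\la$, with weights $1-\e$ and $\e$, and apply Lemma \ref{stab}. We obtain
\begin{equation}\label{err}
|F-F_\la|\lesssim\jx^m\la^{-s+C_0\e}r^{-\gamma}e^{-c_\e|v|^2}.
\end{equation}

\textbf{Step 2. Bootstrap.} Let $\e$ be small. By Proposition \ref{key}(i), $|I_\la|\lessapprox\la^{-5/2}r^{-1}$. So \eqref{err} gives \eqref{hyp} with $s=\frac94$.

Proposition \ref{key}(ii) then gives $|I_\la|\lessapprox\la^{-13/4}r^{-2}$ for $r\ge\la^{-1/2}$. For $r\le\la^{-1/2}$, part (i) gives $\la^{-3}r^{-1}\le\la^{-7/2}r^{-2}$. Hence \eqref{hyp} holds with $s=3$.

A second use of part (ii) gives $|I_\la|\lessapprox\la^{-4}r^{-2}$ for $r\ge\la^{-1/2}$. For $r\le\la^{-1/2}$ we have $\la^{-3}r^{-1}\le\la^{-4+\e}r^{-3+2\e}$. Therefore
\begin{equation}\label{final}
|F-F_\la|\lesssim\jx^m\la^{-4+C_0\e}\,r^{-3+2\e}\,e^{-c_\e|v|^2}.
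\end{equation}

\textbf{Step 3. Conclusion.} Work on a compact subset of the set in (i). There $F_{2\la}-F_\la$ is $O(\la^{-4+C_0\e})$ by \eqref{final}, and its derivatives of order $N$ are $O(\la^N)$ by Corollary \ref{smooth}. By interpolation, its $C^s$ norm is $O(\la^{s-(4-C_0\e)(1-s/N)})$. For $s<4$, $\e$ small and $N$ large, this is summable over $\la=2^j$. This proves (i).

For (ii), the right side of \eqref{final} is integrable against $p(v)$. Locally in $\O$, each $\p_{x_i}$ is a combination of the $D_k$, with coefficients depending only on $x$, plus a vertical field. Under the integral in $v$, the vertical field can be integrated by parts, since its coefficients are homogeneous of degree one. By Proposition \ref{con}, the derivatives of order $N$ of $\int pF_\la\,dv$ in $(t,x)$ are therefore locally $O(\la^N)$. The same interpolation proves (ii).

All the constants depend on $F$ only through the hypotheses, and we never used that $F$ is real.
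\end{proof}

\section{Singularities Created by Collisions}\label{s:opt}

Fix $(t_0,x_0,v_0)$ with $(x_0,v_0)\in\Sigma^\perp$ and $\sigma(x_0,v_0)<t_0<T$. Let $y_1,y_2$ be the two points of tangency and put $n_i=n(y_i)$, $e=\hat v_0$. The frame $(e,n_1,n_2)$ is orthonormal.

Fix a nonzero function $\varphi_0\ge0$ in $C_c^\infty(1,2)$ and a small $p_0>0$. For a continuous function $h(t,x,v)$, define
\[
\widehat h(k)=\int e^{-ikp}\zeta(p/p_0)\,h(t_0,x_0+pn_1,v_0)\,dp,\qquad
\mathcal L_\Lambda(h)=\Lambda^4\int\varphi_0(k/\Lambda)\,\widehat h(k)\,dk .
\]
This is $\Lambda^4$ times a Littlewood--Paley piece of $h$, evaluated at $p=0$. So if $h$ is $C^s$ on the segment $|p|\le2p_0$, then
\begin{equation}\label{LP}
|\mathcal L_\Lambda(h)|\lesssim\Lambda^{4-s}\|h\|_{C^s}.
\end{equation}

\subsection{The quadratic term near the vacuum}

For $g_1,g_2\in C_c^\infty(\O\times\R^3)$, put $f_i(t,x,v)=g_i(X(0),V(0))$ and
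\[
f_{12}(t,x,v)=\int_0^t\big[Q(f_1,f_2)+Q(f_2,f_1)\big](s,X(s),V(s))\,ds .
\]

\begin{proposition}\label{quad}
There are real $g_1,g_2$ such that $\mathcal L_\Lambda(f_{12})$ has a nonzero limit as $\Lambda\to\infty$.
\end{proposition}

\begin{proof}
\textbf{Step 1. Two grazing beams.} Put $x(s,p)=x_0+pn_1-(t_0-s)v_0$. Fix $s_0<t_0$ close to $t_0$. For $s$ near $s_0$ define
\[
\sigma_i(s)=\frac{(x(s,0)-y_i)\cdot v_0}{|v_0|^2}\in(0,s),\qquad v_i(s)=\frac{x(s,0)-y_i}{\sigma_i(s)} .
\]
The point $x(s,0)$ lies in both tangent planes. So
\[
v_1(s)=v_0+a_1n_2,\qquad v_2(s)=v_0+a_2n_1,
\]
with $a_1=(y_2-y_1)\cdot n_2/\sigma_1>0$ and $a_2=(y_1-y_2)\cdot n_1/\sigma_2>0$. In words, particles that graze the obstacle at $y_1$ and $y_2$, with velocities $v_1(s)$ and $v_2(s)$, meet at $x(s,0)$ at time $s$. Their collision can produce the velocity $v_0$.

Take $g_i=(v\cdot n_i)\,b_i(x,v)$. Here $b_i\ge0$ is a bump function with small support, positive at the point $(x(s_0,0)-s_0v_i(s_0),v_i(s_0))$ of $\O\times\R^3$.

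A nearly grazing bounce changes the velocity only slightly, so $f_i$ stays concentrated near one straight trajectory. The loss terms therefore vanish at velocity $v_0$, and by \eqref{carl},
\[
f_{12}(t_0,x_0+pn_1,v_0)=4\iiint\delta(\mathcal G)\,f_1(s,x(s,p),v')\,f_2(s,x(s,p),v'')\,ds\,dv'dv'',
\]
where $\mathcal G=(v'-v_0)\cdot(v''-v_0)$. The integrand is supported near $(s_0,v_1(s_0),v_2(s_0))$.

For small $\varsigma$, consider the backward trajectory that is reflected, across the level surface of $\xi$, at the point of its line where $u=\varsigma$. Let $\mathfrak F_i(s,x,v,\varsigma)$ be the value of $g_i$ at time $0$ on this trajectory. This is a smooth function. For $\varsigma=0$ the reflection does nothing, and for $\phi<0$ the true bounce occurs at $u=\sqrt{-\phi}$. Hence, with $\phi_-=\max\{-\phi,0\}$,
\[
f_i=\mathfrak F_i\big(s,x,v,\sqrt{\phi_-}\big).
\]
At $(s,x(s,0),v_i(s),0)$, the reflected velocity is orthogonal to $n_i$, and its $\varsigma$-derivative is a negative multiple of $n_i$. So at these points
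\begin{equation}\label{amp}
\p_\varsigma\mathfrak F_i=-c_i(s)\,b_i,\qquad c_i(s)>0,
\end{equation}
where $b_i$ is evaluated at the initial point of the trajectory.

\textbf{Step 2. The phase.} Put $\phi_1=\phi(x(s,p),v')$ and $\phi_2=\phi(x(s,p),v'')$. Let $w_1$ be the projection of $v'$ on $n_1^\perp$, and $w_2$ that of $v''$ on $n_2^\perp$. By \eqref{grads}, at $(x(s,0),v_i(s))$ we have
\[
\nabla_x\phi=|\nabla\xi(y_i)|\,n_i,\qquad\nabla_v\phi=-\sigma_i|\nabla\xi(y_i)|\,n_i.
\]
So $(w,\phi_1,\phi_2)$, with $w=(w_1,w_2)\in\R^4$, are local coordinates for $(v',v'')$.

Consider the points $p=0$, $(v',v'')=(v_1(s),v_2(s))$. There $\nabla_{v'}\mathcal G=a_2n_1$ and $\nabla_{v''}\mathcal G=a_1n_2$. In the new coordinates this gives, for every $s$ near $s_0$,
\begin{equation}\label{crit}
\mathcal G=\phi_1=\phi_2=0,\qquad\nabla_w\mathcal G=0,\qquad\p_{\phi_i}\mathcal G\ne0,\qquad\p_p\mathcal G=a_2/\sigma_1>0 .
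\end{equation}

For $h\perp n_i$, with $\xi''=\nabla^2\xi(y_i)$,
\[
\nabla_v^2\phi(h,h)=\sigma_i^2\Big(\xi''(h,h)-\frac{\xi''(h,v_i)^2}{\xi''(v_i,v_i)}\Big).
\]
This form is nonnegative with kernel $\R v_i$. Let $m_i$ be a unit vector orthogonal to $n_i$ and $v_i$. Then the quadratic part of $\mathcal G$ in $w$ is
\[
(e\cdot\delta w_1)(e\cdot\delta w_2)+k_1(m_1\cdot\delta w_1)^2+k_2(m_2\cdot\delta w_2)^2,\qquad k_1,k_2>0 .
\]
Since $v_i\cdot e\ne0$, the vector $m_i$ is not parallel to $e$. So this quadratic form is nondegenerate.

\textbf{Step 3. Asymptotics.} Solve $\mathcal G=0$ for $p=\mathsf P(s,w,\phi_1,\phi_2)$. Then
\[
\widehat{f_{12}}(k)=\int e^{-ik\mathsf P}\,\mathfrak a\,\mathfrak F_1\mathfrak F_2\ ds\,dw\,d\phi_1d\phi_2,
\]
where $\mathfrak a$ is smooth and is positive at the points \eqref{crit}.

Apply stationary phase in $w$ \cite[Theorem 7.7.6]{H}, treating $s$, $\phi_i$ and $\varsigma_i=\sqrt{(\phi_i)_-}$ as parameters. Up to $O(k^{-6})$, we get a sum over $0\le j\le3$ of terms
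\[
k^{-2-j}\int e^{-ik\mathsf P^*(s,\phi_1,\phi_2)}\,\mathfrak a_j(s,\phi_1,\phi_2,\varsigma_1,\varsigma_2)\,ds\,d\phi_1d\phi_2,
\]
with $\mathfrak a_j$ smooth. The leading amplitude $\mathfrak a_0$ is a nonzero constant times a positive function times $\mathfrak F_1\mathfrak F_2$.

By \eqref{crit}, the critical value is $\mathsf P^*=\phi_1\mathsf P_1+\phi_2\mathsf P_2$, with $\mathsf P_1,\mathsf P_2$ smooth and nonvanishing. The substitution $\phi_i\mapsto\phi_i|\mathsf P_i|$ makes the phase $\pm\phi_1\pm\phi_2$ and preserves the form of the amplitudes. For $\mathfrak b\in C_c^\infty(\R^2)$, Taylor's formula in the second variable gives
\[
\int e^{\pm ik\phi}\,\mathfrak b(\phi,\sqrt{\phi_-})\,d\phi=c_\pm k^{-3/2}\,\p_2\mathfrak b(0,0)+O(k^{-2}),\qquad c_\pm\ne0 .
\]
The error is controlled by finitely many derivatives of $\mathfrak b$, so we may apply this in $\phi_1$ and then in $\phi_2$. By \eqref{amp}, as $k\to+\infty$,
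\[
\widehat{f_{12}}(k)=c\,k^{-5}\int\mathfrak w(s)\,b_1b_2\,ds+O(k^{-11/2}),
\]
with $c\ne0$ and $\mathfrak w>0$. The integrand is nonnegative, and positive at $s_0$. The proposition follows from the definition of $\mathcal L_\Lambda$.
\end{proof}

\subsection{Generic data: Proof of Theorem \ref{opt}}

\begin{lemma}\label{ana}
There is $\e_T\in(0,1)$ with the following property. Let $h$ be a bounded continuous complex function within uniform distance $2\e_T$ of a constant in $[0,1]$. Then the datum $\mu h$ has a unique bounded solution on $[0,T]$. It satisfies $|F|\le Ce^{-|v|^2/4}$ and depends holomorphically on $h$, in the uniform norm.
\end{lemma}

\begin{proof}
Write $F=\rho\mu+f$ with $\rho\in[0,1]$. Use the norm \eqref{norm} with $m=\gamma=0$ and with $\vartheta$ decreasing from $\frac13$ to $\frac14$. By conservation of energy, $|Q(f,g)|\lesssim\jv e^{-\vartheta|v|^2}$ when $|f|,|g|\le e^{-\vartheta|v|^2}$. Moreover
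\[
\int_0^t\jv e^{-(\varpi+c|v|^2)(t-s)}ds\lesssim\varpi^{-1/2}.
\]
So in Duhamel's formula for $f$, the linear part has norm at most $\frac12$ for large $\varpi$, and the quadratic part is bounded. The Picard iterates, which are polynomials in $h$, converge uniformly when $\|h-\rho\|_\infty$ is small, independently of $\rho$. Uniqueness follows from the same linear estimate with a smaller $\vartheta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{opt}]
Let $O$ be an open ball that contains a point $(t_0,x_0,v_0)$ as above. For positive integers $j$ and $M$, let $E$ be the set of $h\in\mathcal B$ whose solution satisfies $\|F\|_{C^{4+1/j}(O)}\le M$. By Lemma \ref{ana}, $E$ is closed in $\mathcal B$. Countably many such sets cover all the $h$ for which the theorem fails. So it suffices to show that $E$ has empty interior.

Suppose that $h_0$ is an interior point. Choose $p_0$ so small that the segment in the definition of $\mathcal L_\Lambda$ lies in $O$ and avoids $\Sigma$. Take $g_1,g_2$ from Proposition \ref{quad}, and let $F^z$ be the solution with datum
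\[
z_0\,\mu h_0+z_1g_1+z_2g_2 .
\]
By Lemma \ref{ana}, $F^z$ is defined and holomorphic for $z$ in a product $\mathcal W$ of a complex neighbourhood of $[0,1]$ and two small discs about $0$. These data are compatible, with uniform bounds.

Put $\Phi_\Lambda(z)=\mathcal L_\Lambda(F^z)$. By Theorem \ref{main} and \eqref{LP},
\[
|\Phi_\Lambda|\le C_\e\Lambda^\e\quad\text{on }\mathcal W,\text{ for every }\e>0 .
\]
Since $h_0$ is interior to $E$ and $g_i/\mu\in\mathcal H$, \eqref{LP} also gives
\[
|\Phi_\Lambda|\le C\Lambda^{-1/j}\quad\text{on a real cube centred at }(1,0,0).
\]

We use the two-constants theorem \cite[Section 4.3]{R}. If a holomorphic function is bounded by $M_1$ on a plane domain and by $M_0\le M_1$ on a segment in it, then on each compact subset it is bounded by $M_0^\theta M_1^{1-\theta}$. Here $\theta>0$ depends only on the three sets. Apply this in each of the three variables. Near $z=0$ we get
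\[
|\Phi_\Lambda|\lesssim_\e\Lambda^{\e-\theta/j},
\]
with $\theta>0$ independent of $\e$.

Taking $\e<\theta/j$, Cauchy's estimate gives $\p_{z_1}\p_{z_2}\Phi_\Lambda(0)\to0$ as $\Lambda\to\infty$. But $F^0=0$, so Duhamel's formula gives $\p_{z_1}\p_{z_2}F^z|_{z=0}=f_{12}$. This contradicts Proposition \ref{quad}.
\end{proof}

\begin{remark}
The mechanism of Proposition \ref{quad} should repeat itself. For a ball of radius $R$, it adds the squares of the distances of two singular lines from the centre. This suggests weaker and weaker singularities on the lines at distance $\sqrt kR$, for every integer $k\geq2$. We have proved this only for $k=2$.
\end{remark}

\end{document}
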